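\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\begin{document}

\title{A dimension-free formula for the fundamental gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded convex domain with Dirichlet eigenvalues $\lambda_k$ and normalized eigenfunctions $\phi_k$. Let $\sigma$ be the largest standard deviation of a coordinate with respect to the measure $\phi_1^2\,dx$. We prove that, for every $n$,
$$\frac{1}{15\,\sigma^2}\le\lambda_2-\lambda_1\le\frac1{\sigma^2}.$$
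As a consequence, the fundamental gap is computed to within a factor of $15$ by cutting $\Omega$ with a hyperplane. We also prove that every second eigenfunction has a universal correlation with a linear function times $\phi_1$, and that $\lambda_{n+2}-\lambda_2\ge(\lambda_2-\lambda_1)/61$. These last two properties fail for general log-concave measures. All results hold with an arbitrary bounded convex potential.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded convex domain of diameter $d$, and let $V$ be a bounded convex function on $\Omega$. The case $V=0$ is already of full interest. We write $\lambda_1<\lambda_2\le\cdots$ for the Dirichlet eigenvalues of $-\Delta+V$, and $\phi_1>0,\phi_2,\ldots$ for real orthonormal eigenfunctions. The \emph{fundamental gap} is
$$\gamma:=\lambda_2-\lambda_1 .$$
It is the exponential rate at which a normalized temperature profile in $\Omega$ settles into the shape $\phi_1$. Lu and Rowlett \cite{lr} begin their study of simplices by asking how this number is related to the geometry of $\Omega$. The best known answer is the following, which completed a line of work going back to \cite{swyy}.

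\begin{theorem}[Andrews--Clutterbuck \cite{ac}]
For every such $\Omega$ and $V$, $\gamma\ge3\pi^2/d^2$.
\end{theorem}

The constant is sharp, and the inequality was made strict and quantitative in \cite{abf}. For a given domain, however, the diameter may be the wrong length. The unit cube has $\gamma=3\pi^2$ and $d^2=n$. A triangle of unit diameter and small height $h$ has gap of order $h^{-4/3}$, because its low eigenfunctions live in a region of length $h^{2/3}$ \cite{fs,lr}. The relevant length was found for planar domains by Jerison \cite{j} (see also \cite{gj}), and Beck \cite{beck} studied the localization of $\phi_1$ in $\R^n$ with constants depending on $n$. We address the following question.
\begin{quote}
Which length determines the fundamental gap of a convex domain, with constants that depend neither on the domain nor on the dimension?
\end{quote}

The candidate is the \emph{spread} $\sigma$ of the ground state,
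$$\sigma^2:=\max_{|e|=1}\int_\Omega\langle x-\bar x,e\rangle^2\phi_1^2\,dx,\qquad \bar x:=\int_\Omega x\,\phi_1^2\,dx .$$
The trial functions $\langle x-\bar x,e\rangle\phi_1$ of Payne, P\'olya and Weinberger \cite{ppw} give $\gamma\sigma^2\le1$. For a box with longest side $a$ and $V=0$,
$$\gamma=\frac{3\pi^2}{a^2},\qquad \sigma^2=a^2\Big(\frac1{12}-\frac1{2\pi^2}\Big),\qquad\gamma\sigma^2=0.967\ldots,$$
whatever the dimension and the other sides may be. Our first result says that these trial functions are never far from optimal. It has a form involving only \emph{first} eigenvalues of convex sets. Let
$$\Lambda:=\inf\max\{\lambda_1(\Omega_+),\lambda_1(\Omega_-)\},$$
where the infimum is over all ways of cutting $\Omega$ into two pieces $\Omega_\pm$ by a hyperplane.

\begin{theorem}\label{th:gap}
For every $n$, $\Omega$ and $V$,
$$\lambda_2-\lambda_1\ \le\ \Lambda-\lambda_1\ \le\ \frac1{\sigma^2}\ \le\ 15\,(\lambda_2-\lambda_1).$$
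\end{theorem}

If arbitrary cuts are allowed, the infimum defining $\Lambda$ equals $\lambda_2$, and the best cut is a nodal set. Theorem \ref{th:gap} may therefore be read as follows.
\begin{quote}
In every dimension, a flat cut finds the fundamental gap to within a factor of $15$.
\end{quote}
The next result explains why. The second eigenfunction itself has a large linear part.

\begin{theorem}\label{th:lin}
Every normalized eigenfunction $\phi_2$ for $\lambda_2$ satisfies
$$(\lambda_2-\lambda_1)\,\Big|\int_\Omega x\,\phi_1\phi_2\,dx\Big|^2\ge\frac1{60}.$$
In particular, for some direction $e$, the square of the cosine of the angle in $L^2(\Omega)$ between $\phi_2$ and $\langle x-\bar x,e\rangle\phi_1$ is at least $1/60$.
\end{theorem}

In quantum mechanics the left side is called the oscillator strength of the first transition, and it is at most $1$. Our last result says that, in units of the gap, the low spectrum is about as sparse as that of a harmonic oscillator.

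\begin{theorem}\label{th:high}
For every $n$, $\Omega$ and $V$,
$$\lambda_{n+2}-\lambda_2\ge\frac{\lambda_2-\lambda_1}{61}.$$
Moreover, for each $\rho\ge1$, the number of indices $k$ with $\lambda_k-\lambda_1\le\rho(\lambda_2-\lambda_1)$ is at most $(n+1)^{17\rho^2\log^2(32\rho)}$.
\end{theorem}

The cube shows that $n+2$ cannot be replaced by $n+1$, and that the count must be allowed to grow like a power of $n$.

Let us place these results. The measure $\phi_1^2\,dx$ is log-concave \cite{bl}, and $1/\gamma$ is its Poincar\'e constant. Thus the last inequality in Theorem \ref{th:gap} is the Kannan--Lov\'asz--Simonovits conjecture \cite{kls} for these measures, with constant $15$. Klartag's theorem \cite{k23} gives it with $C\log n$ in place of $15$. The general conjecture has been advancing quickly, and any proof of it yields Theorem \ref{th:gap} with some universal constant; our argument does not depend on those developments. Theorems \ref{th:lin} and \ref{th:high} cannot be deduced from log-concavity at all, because their analogues are \emph{false} for log-concave measures, even on the line (see \S\ref{s:end}). The closest earlier results known to us are qualitative. For regular log-concave measures, the gradient of a first nonconstant eigenfunction has nonzero mean, so its eigenvalue has multiplicity at most $n$ \cite{k09,bk}.

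The proof starts from an inequality in \cite{k09,bk,k23}, which bounds the Hessian term in Bochner's formula from above by the mean gradient. The new step is to bound that term from \emph{below}. We compose the eigenfunction with the stochastic flow of the drift Laplacian, which eventually removes all of its variance. The classical equation for the Hessian of $\log\phi_1$, familiar from concavity proofs such as \cite{swyy}, shows that the Hessian term can only decrease along the flow. We then show that every loss of variance has to be paid for by such a decrease. Following a martingale of random measures in this way is in the spirit of Eldan's stochastic localization \cite{eldan}, although the process is different.

In \S2 we collect the properties of the drift Laplacian of a ground state. The lower bound for the Hessian term is proved in \S3. It is applied in \S4 to smooth potentials on $\R^n$. In \S5 we pass to convex domains, derive two corollaries, and discuss the constants.

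\section{The drift Laplacian of a ground state}

We call a potential $V:\R^n\to\R$ \emph{regular} if it is smooth, its derivatives of each order $\ge2$ are bounded, and
$$aI\le\n^2V\le bI\quad\text{for some }0<a\le b .$$
In \S\S2--4, $V$ is regular, and $\lambda_k,\phi_k,\gamma,\sigma$ refer to $-\Delta+V$ on $\R^n$. The numbers $a,b$ serve only to justify calculations and do not enter the final estimates. Put
$$U:=-2\log\phi_1,\qquad d\mu:=e^{-U}dx,\qquad H:=\n^2U,\qquad L:=\Delta-\n U\cdot\n .$$
Multiplication by $\phi_1$ is a unitary map from $L^2(\mu)$ to $L^2(dx)$ which carries $A:=-L$ to $-\Delta+V-\lambda_1$. Hence $A$ is self-adjoint with core $C_c^\infty(\R^n)$, and
$$Af_k=(\lambda_k-\lambda_1)f_k,\qquad f_k:=\phi_k/\phi_1 .$$
We write $P_s:=e^{-sA}$, and $\|\cdot\|$ and $\Var$ for the norm and the variance with respect to $\mu$. The \emph{Dirichlet energy} and the \emph{Hessian energy} are
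$$D(g):=\int|\n g|^2\,d\mu,\qquad Q(g):=\int\langle H\n g,\n g\rangle\,d\mu .$$
For vector-valued $g$, operators act on each component and quadratic quantities are summed over the components.

The variational principle gives $\gamma\Var(g)\le D(g)$. Taking $g$ linear, we get
\begin{equation}\label{eq:ppw}
\gamma\sigma^2\le1 .
\end{equation}
If $g$ is a scalar function in the domain of $A$, then $Ag$ has mean zero, and integration by parts gives
\begin{equation}\label{eq:mean}
\int\n g\,d\mu=\int x\,Ag\,d\mu,\qquad\text{so}\qquad\Big|\int\n g\,d\mu\Big|\le\sigma\|Ag\| .
\end{equation}

\begin{lemma}\label{le:H}
We have $\sqrt{2a}\,I\le H\le\sqrt{2b}\,I$, and every derivative of $U$ has at most polynomial growth. With $L$ acting entrywise,
\begin{equation}\label{eq:ric}
LH=H^2-2\n^2V\le H^2
\end{equation}
in the sense of symmetric matrices.
\end{lemma}

\begin{proof}
The bounds on $H$ are due to Brascamp and Lieb. We recall the argument. By \cite[Theorem 4.3]{bl}, if $\alpha I\le-\n^2\log u\le\beta I$, then $e^{t\Delta}u$ satisfies the same bounds with $\alpha/(1+2t\alpha)$ and $\beta/(1+2t\beta)$. Multiplication by $e^{-tV}$ adds $ta$ and $tb$ to the two bounds. By the Trotter formula, $e^{t(\Delta-V)}$ therefore preserves the bounds $\alpha=\sqrt{a/2}$ and $\beta=\sqrt{b/2}$. Start from a Gaussian, normalize, and let $t\to\infty$ to obtain these bounds for $\phi_1$.

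The eigenvalue equation reads
\begin{equation}\label{eq:U}
\Delta U=\tfrac12|\n U|^2-2(V-\lambda_1).
\end{equation}
Since $H$ is bounded, Schauder estimates on unit balls show inductively that all derivatives of $U$ grow at most polynomially. Differentiating \eqref{eq:U} twice gives
$$\Delta H=\n U\cdot\n H+H^2-2\n^2V,$$
which is \eqref{eq:ric}.
\end{proof}

In particular $\mu$ has Gaussian decay, and $Q$ is continuous on the Sobolev space $H^1(\mu)$. The next lemma is known; see \cite{bgl} for the identity and \cite{bk,k23} for the inequality.

\begin{lemma}\label{le:boch}
If $g$ is in the domain of $A$, then $\n g\in H^1(\mu)$ and
\begin{equation}\label{eq:boch}
\|Ag\|^2=D(\n g)+Q(g).
\end{equation}
Consequently,
\begin{equation}\label{eq:Qup}
Q(g)\le\|Ag\|^2-\gamma D(g)+\gamma\Big|\int\n g\,d\mu\Big|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $g\in C_c^\infty$ we have $\n Lg=L\n g-H\n g$. Pairing this with $\n g$ gives \eqref{eq:boch}, which extends by density. For \eqref{eq:Qup}, use
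$$D(\n g)\ge\gamma\Var(\n g)=\gamma D(g)-\gamma\Big|\int\n g\,d\mu\Big|^2 .\qedhere$$
\end{proof}

\section{The Hessian energy controls the variance}

The following proposition is the core of the paper. It shows that a function with moderate Dirichlet energy cannot keep its gradient in the directions where $H$ is small.

\begin{proposition}\label{pr:main}
Let $V$ be regular with $\gamma=1$. Let $s_0\ge1$ and $T>0$, and put $\ell:=s_0+\log2$. Then every $g\in H^1(\mu)$ satisfies
\begin{equation}\label{eq:main}
\big(1-\sigma e^{-s_0}\sqrt{2T}\big)\Var(g)^{1/2}\le\Big(2(\ell^2-\ell)\,Q(g)+\frac{\ell}{T}\,D(g)\Big)^{1/2}.
\end{equation}
\end{proposition}

By density we may assume throughout this section that $g$ is a constant plus a function in $C_c^\infty$, and that $\int g\,d\mu=0$.

\subsection{The stochastic flow}
Let $B$ be a standard Brownian motion in $\R^n$. For all starting points $x$, using the \emph{same} $B$, solve
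$$X_t(x)=x-\int_0^t\n U(X_r(x))\,dr+\sqrt2\,B_t .$$
This diffusion has generator $L$, semigroup $P_t$ and invariant measure $\mu$. We use the standard theory of such flows \cite{ku}. Define the random function
$$G_t(x):=g(X_t(x)).$$
For each path $B$, the function $X_t-\sqrt2B_t$ solves an ordinary differential equation with smooth and globally Lipschitz right side. By Lemma \ref{le:H} and Gronwall's inequality, each $x$-derivative of $G_t$ is bounded by a polynomial in $|x|+\sup_{r\le t}|B_r|$, locally uniformly in $t$. This justifies the differentiations under the integral sign and the integrations by parts below.

Writing $\E$ for the expectation over $B$, we follow four quantities:
\begin{align*}
D_t&:=\E\,D(G_t), & Q_t&:=\E\,Q(G_t),\\
K_t&:=\E\int|H\n G_t|^2\,d\mu, & M_t&:=\E\,\Big|\int\n G_t\,d\mu\Big|^2 .
\end{align*}

\begin{lemma}\label{le:flow}
We have $D_t'=-2Q_t$ and $Q_t'\le-K_t$. Moreover,
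\begin{equation}\label{eq:budget}
\int_0^\infty K_t\,dt\le Q(g),\qquad\int_0^\infty tK_t\,dt\le\frac12D(g),\qquad\int_0^\infty M_t\,dt=\frac12\Var(g).
\end{equation}
\end{lemma}

\begin{proof}
The pair $(X_t(x),X_t(y))$ is a diffusion with generator
$$\cL=L_x+L_y+2\sum_i\pa_{x_i}\pa_{y_i}=\sum_i(\pa_{x_i}+\pa_{y_i})^2-\n U(x)\cdot\n_x-\n U(y)\cdot\n_y .$$
Hence $u(t,x,y):=\E[G_t(x)G_t(y)]$ solves the backward Kolmogorov equation $\pa_tu=\cL u$. Consider the positive semidefinite matrix $R(t,x)$ with entries
$$R_{ij}(t,x):=\E[\pa_iG_t(x)\,\pa_jG_t(x)]=(\pa_{x_i}\pa_{y_j}u)(t,x,x).$$
We have $\pa_{x_i}\cL=\cL\pa_{x_i}-\sum_kH_{ik}(x)\pa_{x_k}$, and similarly in $y$. Also $(\cL v)(x,x)=L[v(x,x)]$ for every smooth $v$. Therefore
$$\pa_tR=LR-HR-RH .$$
Now
$$D_t=\int\tr R\,d\mu,\qquad Q_t=\int\tr(HR)\,d\mu,\qquad K_t=\int\tr(H^2R)\,d\mu .$$
Since $L$ is symmetric and annihilates constants, $D_t'=-2Q_t$. By \eqref{eq:ric} and $R\ge0$,
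$$Q_t'=\int\tr\big((LH-2H^2)R\big)\,d\mu\le-K_t .$$

Lemma \ref{le:H} gives $\sqrt{2a}\,D_t\le Q_t\le\sqrt{2b}\,D_t$, so both $D_t$ and $Q_t$ decay exponentially. It follows that $\int_0^\infty K_t\,dt\le Q_0$ and
$$\int_0^\infty tK_t\,dt\le-\int_0^\infty tQ_t'\,dt=\int_0^\infty Q_t\,dt=\frac12D_0 .$$

Finally, let
$$p(t):=\E\Big(\int G_t\,d\mu\Big)^2=\iint u(t,x,y)\,d\mu(x)\,d\mu(y).$$
Then $p(0)=0$. The terms $L_xu$ and $L_yu$ integrate to zero, so
$$p'(t)=2\sum_i\iint\pa_{x_i}\pa_{y_i}u\,d\mu(x)\,d\mu(y)=2M_t .$$
By the invariance of $\mu$ we have $\E\int G_t^2\,d\mu=\Var(g)$, and hence
\begin{equation}\label{eq:var}
\E\Var(G_t)=\Var(g)-p(t).
\end{equation}
The left side is at most $D_t$, which tends to zero. Thus $p(t)\to\Var(g)$, and this is the last assertion in \eqref{eq:budget}.
\end{proof}

\subsection{The mean gradient}
By Lemma \ref{le:flow}, variance is lost at the rate $2M_t$, and Hessian energy is lost at least at the rate $K_t$. We now compare the two rates.

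\begin{lemma}\label{le:M}
For all $t\ge0$ and $s\ge1$,
$$M_t^{1/2}\le\int_t^{t+s}K_r^{1/2}\,dr+\sigma e^{-s}\Var(g)^{1/2}.$$
\end{lemma}

\begin{proof}
Fix the path $B$. We have $\pa_r\n P_rG_t=L\n P_rG_t-H\n P_rG_t$. Integration with respect to $\mu$ and over $0\le r\le s$ gives
\begin{equation}\label{eq:duh}
\int\n G_t\,d\mu=\int_0^s\Big(\int H\n P_rG_t\,d\mu\Big)dr+\int\n P_sG_t\,d\mu .
\end{equation}

Let $X'$ be an independent copy of the flow, with expectation $\E'$. Then $P_rG_t=\E'[G_t\circ X_r']$. By the flow property, the random function $G_t\circ X_r'=g\circ X_t\circ X_r'$ has the same law as $G_{t+r}$. Jensen's inequality therefore gives
$$\E\,\Big|\int H\n P_rG_t\,d\mu\Big|^2\le\E\,\E'\int\big|H\n(G_t\circ X_r')\big|^2d\mu=K_{t+r}.$$

For the last term in \eqref{eq:duh}, note that the nonzero spectrum of $A$ lies in $[1,\infty)$, and that $ze^{-zs}\le e^{-s}$ for $z,s\ge1$. By \eqref{eq:mean},
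$$\Big|\int\n P_sG_t\,d\mu\Big|\le\sigma\|AP_sG_t\|\le\sigma e^{-s}\Var(G_t)^{1/2}.$$
By \eqref{eq:var}, $\E\Var(G_t)\le\Var(g)$. The lemma follows by taking the $L^2$ norm of \eqref{eq:duh} with respect to $\E$ and using Minkowski's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{pr:main}}
We apply Lemma \ref{le:M} with a slowly increasing $s$, namely
$$s(t):=s_0+\log(1+t/T).$$
Then
\begin{equation}\label{eq:tail}
\int_0^\infty e^{-2s(t)}dt=Te^{-2s_0}.
\end{equation}
Since $(s^2)''=2(1-s)/(T+t)^2\le0$, the function $s^2$ lies below its tangent line at $t=T$:
\begin{equation}\label{eq:tan}
s(t)^2\le\ell^2-\ell+\frac{\ell}{T}\,t .
\end{equation}

If $t\le r\le t+s(t)$, then $s(t)\le s(r)$ and $t\in[r-s(r),r]$. Hence, by the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
\int_0^\infty\Big(\int_t^{t+s(t)}K_r^{1/2}dr\Big)^2dt&\le\int_0^\infty s(t)\int_t^{t+s(t)}K_r\,dr\,dt\\
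&\le\int_0^\infty s(r)^2K_r\,dr\ \le\ (\ell^2-\ell)\,Q(g)+\frac{\ell}{2T}\,D(g).
\end{align*}
The last step uses \eqref{eq:tan} and the first two parts of \eqref{eq:budget}. Now take the norm in $L^2((0,\infty),dt)$ of the inequality in Lemma \ref{le:M}. By \eqref{eq:tail} and the third part of \eqref{eq:budget},
$$\Big(\frac{\Var(g)}2\Big)^{1/2}\le\Big((\ell^2-\ell)\,Q(g)+\frac{\ell}{2T}\,D(g)\Big)^{1/2}+\sigma e^{-s_0}\sqrt T\,\Var(g)^{1/2}.$$
This is \eqref{eq:main}. \qed

\section{The estimates hold for regular potentials}

The three propositions in this section come from three choices of $s_0$ and $T$. Their statements are invariant under dilations, which preserve the class of regular potentials. In the proofs we therefore assume $\gamma=1$, so that $\sigma\le1$ by \eqref{eq:ppw}.

\subsection{The gap}

\begin{proposition}\label{pr:gap}
If $V$ is regular, then $\gamma\sigma^2\ge1/15$.
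\end{proposition}

\begin{proof}
Take $g=f_2$, so that $\Var(g)=D(g)=\|Ag\|^2=1$. By \eqref{eq:Qup} and \eqref{eq:mean},
$$Q(g)\le\Big|\int\n g\,d\mu\Big|^2\le\sigma^2 .$$
With $s_0=1$ and $T=1/(2\sigma^2)$, inequality \eqref{eq:main} becomes
$$1-e^{-1}\le\big(2(\ell^2-\ell)\sigma^2+2\ell\sigma^2\big)^{1/2}=\sqrt2\,(1+\log2)\,\sigma .$$
Thus $\sigma^2>0.069>1/15$.
\end{proof}

\subsection{Eigenfunctions close to the second}

\begin{proposition}\label{pr:lin}
Let $V$ be regular and $m\ge2$, and suppose that $\rho:=(\lambda_m-\lambda_1)/\gamma\le62/61$. If $g=\sum_{k=2}^mc_kf_k$ with $\sum c_k^2=1$, then
$$\frac1\gamma\Big|\int\n g\,d\mu\Big|^2>\frac1{60}-\rho(\rho-1).$$
In particular, $\lambda_{n+2}-\lambda_1>\frac{62}{61}\gamma$.
\end{proposition}

\begin{proof}
We have $\Var(g)=1$ and $D(g)\le62/61$. We claim that $Q(g)>1/60$. If not, apply \eqref{eq:main} with $s_0=15/4$ and $T=30$. Since $e^{-15/4}\sqrt{60}<0.1822$ and $\ell<4.4432$, this gives
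$$0.668<(1-0.1822)^2\le\frac{\ell^2-\ell}{30}+\frac{62}{61}\cdot\frac{\ell}{30}<0.661,$$
which is absurd. On the other hand, $\|Ag\|^2-D(g)\le\rho(\rho-1)$ by the spectral theorem. The first assertion now follows from \eqref{eq:Qup}.

The span of $f_2,\ldots,f_{n+2}$ has dimension $n+1$, so it contains a unit vector $g$ with $\int\n g\,d\mu=0$. If $\rho=\lambda_{n+2}-\lambda_1\le62/61$, the first assertion gives
$$\frac1{60}<\rho(\rho-1)\le\frac{62}{3721},$$
which is false.
\end{proof}

\subsection{Higher eigenvalues}

\begin{proposition}\label{pr:count}
Let $V$ be regular and $\rho\ge1$. If $\lambda_m-\lambda_1\le\rho\gamma$, then
$$m\le(n+1)^{17\rho^2\log^2(32\rho)}.$$
\end{proposition}

\begin{proof}
Take $s_0=\log(16\rho)$ and $T=32\rho^2$ in \eqref{eq:main}. Then $\sigma e^{-s_0}\sqrt{2T}\le1/2$ and $\ell=\log(32\rho)\le4\rho$. Squaring, we obtain
\begin{equation}\label{eq:weak}
\Var(h)\le8\ell^2Q(h)+\frac1{2\rho}D(h),\qquad h\in H^1(\mu).
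\end{equation}
By summing over components, this also holds for vector-valued $h$.

Let $J:=\lfloor16\rho^2\ell^2\rfloor+1\le17\rho^2\ell^2$, and suppose that $m>(n+1)^J$. For $g$ in the span of $f_2,\ldots,f_m$, define
$$g_0:=g,\qquad h_j:=A^{-1/2}\Big(g_j-\int g_j\,d\mu\Big),\qquad g_{j+1}:=\n h_j .$$
The function $g_j$ takes values in $\R^{n^j}$ and depends linearly on $g$. By induction and Lemma \ref{le:boch}, $g_j\in H^1(\mu)$ and $h_j$ is in the domain of $A$. Since $m-1>n+n^2+\cdots+n^J$, we may choose $g$ with $\|g\|=1$ and $\int g_j\,d\mu=0$ for all $0\le j\le J$.

For $0\le j<J$ we then have $\|g_{j+1}\|^2=D(h_j)=\|g_j\|^2=1$, and \eqref{eq:boch} reads
$$D(g_j)=D(g_{j+1})+Q(h_j).$$
In particular $D(g_j)\le D(g)\le\rho$. By the Cauchy--Schwarz inequality,
$$\Var(h_j)=\|A^{-1/2}g_j\|^2\ge\frac1{D(g_j)}\ge\frac1\rho .$$
Hence \eqref{eq:weak} gives $Q(h_j)\ge1/(16\rho\ell^2)$. Summing over $j$, we get $\rho\ge J/(16\rho\ell^2)$, which contradicts the choice of $J$.
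\end{proof}

\section{Proofs of Theorems \ref{th:gap}, \ref{th:lin} and \ref{th:high}}

We return to a bounded convex domain $\Omega$ with a bounded convex potential $V$. After adding a constant, we may assume $V\ge0$.

\subsection{Approximation by regular potentials}

\begin{lemma}\label{le:app}
There is a sequence of regular potentials $V_j$, with eigenvalues $\lambda_{k,j}$ and orthonormal eigenfunctions $\phi_{k,j}$, such that for every $k$,
$$\lambda_{k,j}\to\lambda_k,\qquad\int_{\R^n}(1+|x|^2)\,|\phi_{k,j}-\phi_k|^2\,dx\to0 .$$
Here $(\phi_k)$ is some orthonormal basis of Dirichlet eigenfunctions of $-\Delta+V$ on $\Omega$, extended by zero.
\end{lemma}

\begin{proof}
Let
$$W_j(x):=\inf_{y\in\Omega}\big\{V(y)+j|x-y|^2\big\}.$$
This function is convex, and $W_j-j|x|^2$ is concave, so $0\le\n^2W_j\le2jI$. Also $W_j\ge j\dist(x,\Omega)^2$ everywhere, and $W_j$ increases to $V$ on $\Omega$. Let $\eta_j\ge0$ be an even mollifier supported in the ball of radius $1/j$, and set
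$$V_j:=W_j*\eta_j+|x|^2/j .$$
Then $V_j$ is regular, and $W_j\le V_j\le W_j+(1+|x|^2)/j$.

Using test functions in $H_0^1(\Omega)$ in the min-max principle, we get $\limsup_j\lambda_{k,j}\le\lambda_k$. Hence, for each $k$, the functions $\phi_{k,j}$ are bounded in $H^1(\R^n)$, and
$$\int\dist(x,\Omega)^2\phi_{k,j}^2\,dx\le C_k/j .$$
Along a diagonal subsequence, $\lambda_{k,j}\to\lambda_k^*\le\lambda_k$, and $\phi_{k,j}$ converges to some $\phi_k$, weakly in $H^1(\R^n)$ and strongly in $L^2((1+|x|^2)dx)$. The $\phi_k$ are orthonormal and vanish outside $\Omega$. They lie in $H^1_0(\Omega)$, because $\pa\Omega$ is Lipschitz.

Since $V_j\to V$ boundedly on $\Omega$, we can pass to the limit in the weak form of the equation. Thus $\phi_k$ is a Dirichlet eigenfunction with eigenvalue $\lambda_k^*$. Now $\phi_1,\ldots,\phi_k$ are orthonormal eigenfunctions with eigenvalues at most $\lambda_k^*$, so $\lambda_k\le\lambda_k^*$. Hence $\lambda_k^*=\lambda_k$ for all $k$, and the $\phi_k$ form a basis.
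\end{proof}

\subsection{Proof of Theorem \ref{th:gap}}
By Lemma \ref{le:app}, the gap and the spread of $V_j$ converge to those of $(\Omega,V)$. Proposition \ref{pr:gap} then gives $1/\sigma^2\le15\gamma$. The inequality $\lambda_2\le\Lambda$ is the min-max principle applied to the ground states of $\Omega_+$ and $\Omega_-$.

It remains to prove $\Lambda-\lambda_1\le1/\sigma^2$. Let $e$ be a direction attaining $\sigma$, and let $(c_-,c_+)$ be the range of $\langle x,e\rangle$ on $\Omega$. For $c$ in this range, let $\Omega_\pm:=\{x\in\Omega:\pm(\langle x,e\rangle-c)>0\}$. For Lipschitz $h$ we have the identity
$$\int_\Omega|\n(h\phi_1)|^2+(V-\lambda_1)h^2\phi_1^2\,dx=\int_\Omega|\n h|^2\phi_1^2\,dx .$$
Taking $h=(\langle x,e\rangle-c)_\pm$, we find
$$\lambda_1(\Omega_\pm)-\lambda_1\le r_\pm(c):=\frac{\int_{\Omega_\pm}\phi_1^2\,dx}{\int_{\Omega_\pm}(\langle x,e\rangle-c)^2\phi_1^2\,dx}.$$
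The functions $r_\pm$ are continuous. As $c\to c_\pm$, $r_\pm$ tends to infinity while $r_\mp$ stays bounded. So $r_+(c)=r_-(c)$ for some $c$. Adding numerators and denominators shows that the common value is
$$\Big(\int_\Omega(\langle x,e\rangle-c)^2\phi_1^2\,dx\Big)^{-1}\le\frac1{\sigma^2}.$$
\qed

\subsection{Proofs of Theorems \ref{th:lin} and \ref{th:high}}
Let $\lambda_2=\cdots=\lambda_m<\lambda_{m+1}$. In the basis of Lemma \ref{le:app}, any normalized second eigenfunction has the form $\psi=\sum_{k=2}^mc_k\phi_k$ with $\sum c_k^2=1$. Apply Proposition \ref{pr:lin} to $V_j$ and $g_j:=\sum c_k\phi_{k,j}/\phi_{1,j}$. The corresponding ratio $\rho$ tends to $1$. By \eqref{eq:mean} and Lemma \ref{le:app},
$$\int\n g_j\,\phi_{1,j}^2\,dx=\sum_{k=2}^mc_k(\lambda_{k,j}-\lambda_{1,j})\int x\,\phi_{1,j}\phi_{k,j}\,dx\ \longrightarrow\ \gamma\int_\Omega x\,\phi_1\psi\,dx .$$
Hence $\gamma|\int x\phi_1\psi\,dx|^2\ge1/60$. If $e$ is the direction of this vector integral, the squared cosine in Theorem \ref{th:lin} is at least $1/(60\gamma\sigma^2)\ge1/60$. This proves Theorem \ref{th:lin}.

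The first part of Theorem \ref{th:high} is the limit of the last assertion of Proposition \ref{pr:lin}. For the second part, suppose that $\lambda_m-\lambda_1\le\rho\gamma$, and let $\rho'>\rho$. For large $j$, the hypothesis of Proposition \ref{pr:count} holds for $V_j$ and $\rho'$. Letting $\rho'\downarrow\rho$ gives the stated bound for $m$. \qed

\subsection{Two corollaries}
For symmetric domains, the Andrews--Clutterbuck bound improves by a factor of order $n$. The cube shows that this order is correct.

\begin{cor}
Let $V=0$, and suppose that the symmetry group of $\Omega$ acts irreducibly on $\R^n$. Then $d^2(\lambda_2-\lambda_1)\ge2n/15$.
\end{cor}

\begin{proof}
The covariance matrix of $\phi_1^2\,dx$ commutes with the group, so it equals $\sigma^2I$. Therefore
$$2n\sigma^2=\iint|x-y|^2\phi_1(x)^2\phi_1(y)^2\,dx\,dy\le d^2,$$
and Theorem \ref{th:gap} applies.
\end{proof}

Theorem \ref{th:lin} prevents a nodal domain of $\phi_2$ from retreating into a corner where the ground state has little mass.

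\begin{cor}
There is a universal constant $c>0$ such that each nodal domain $N$ of a second eigenfunction satisfies $\int_N\phi_1^2\,dx\ge c$.
\end{cor}

\begin{proof}
Use norms with respect to $d\mu=\phi_1^2\,dx$. Let $f=\phi_2/\phi_1$ and $h=\sqrt\gamma\,\langle x-\bar x,e\rangle$, where $e$ is the direction of $\int x\phi_1\phi_2\,dx$. Then $\|f\|_2=1$ and $\|h\|_2\le1$. Since $\mu$ is log-concave, Borell's lemma \cite{bo} gives $\|h\|_4\le C$ with $C$ universal. By Theorem \ref{th:lin} and H\"older's inequality,
$$60^{-1/2}\le\int fh\,d\mu\le\|f\|_1^{1/2}\|f\|_2^{1/2}\|h\|_4\le C\|f\|_1^{1/2}.$$
By Courant's theorem, $N$ is one of the sets $\{\pm f>0\}$. Since $f$ has mean zero,
$$\tfrac12\|f\|_1=\int_N|f|\,d\mu\le\mu(N)^{1/2}.\qedhere$$
\end{proof}

\subsection{Concluding remarks}\label{s:end}
The proof uses more than the log-concavity of $\phi_1$, and it has to. Consider the normalized weight proportional to $e^{-x}$ on $[0,R]$. The nonzero Neumann eigenvalues of its drift Laplacian are
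$$\frac14+\frac{k^2\pi^2}{R^2},\qquad k\ge1 .$$
As $R\to\infty$, arbitrarily many of them crowd at the first, so both parts of Theorem \ref{th:high} fail. The first nonconstant eigenfunction has derivative $f'=e^{x/2}\sin(\pi x/R)$, so
$$\frac{(\int f'\,d\mu)^2}{\int(f')^2\,d\mu}=O(R^{-3}),$$
and Theorem \ref{th:lin} fails as well. What distinguishes ground states is the inequality $LH\le H^2$, through which the convexity of the potential enters a second time.

We do not claim that the constants $15$, $60$ and $61$ are optimal. The bound $\gamma\sigma^2\le1$ is sharp in the limit of the harmonic oscillator. In the other direction, take $V(x)=x$ on a long interval $(0,R)$. The limit as $R\to\infty$ is the Airy operator on the half-line, which also governs thin right triangles. If $-a_1>-a_2$ are the first two zeros of the Airy function, then for this operator
$$\gamma\sigma^2=\frac4{45}\,a_1^2(a_2-a_1)=0.850\ldots,\qquad\gamma\Big|\int x\phi_1\phi_2\,dx\Big|^2=\frac4{(a_2-a_1)^3}=0.746\ldots .$$

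\begin{question}
Are these two numbers the sharp lower bounds in all dimensions?
\end{question}

\begin{question}
What is the smallest power $p$ for which the exponent in the second part of Theorem \ref{th:high} can be replaced by $C\rho^p$?
\end{question}

Our proof gives every $p>2$.

\end{document}
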